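\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\pl}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Hess}{\operatorname{Hess}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Uniform Sobolev estimates in indefinite signature]{Uniform Sobolev estimates for non-trapping metrics of indefinite signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
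The wave operator of every non-trapping, long-range, asymptotically flat Lorentzian metric on $\R^n$, $n\geq 3$, has a resolvent bounded from $L^{2n/(n+2)}$ to $L^{2n/(n-2)}$, uniformly in the complex spectral parameter. No smallness, symmetry or spectral assumption is needed. For non-trapping metrics of any signature, the corresponding inequality can fail only near energies that carry a bound state. This extends the non-elliptic case of the Kenig--Ruiz--Sogge theorem to variable coefficients.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns pseudo-Riemannian metrics on $\R^n$, $n\geq3$, that approach a constant metric at infinity. A smooth metric $g$, of any signature, is \emph{asymptotically flat} if there are an invertible real symmetric matrix $G$ and a number $\delta\in(0,1)$ such that
\begin{equation}\label{af}
|\pl^\beta (g^{jk}(x)-G^{jk})|\leq C_\beta\jb{x}^{-\delta-|\beta|}\quad\text{for all }\beta .
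\end{equation}
We write $D=-i\pl$ and $\Delta_g=|g|^{-1/2}D_j|g|^{1/2}g^{jk}D_k$. The metric is \emph{Lorentzian} when $G=\operatorname{diag}(-1,1,\dots,1)$. In that case $\Delta_g$ is the wave operator, and $\Delta_g+m^2$ is the Klein--Gordon operator of mass $m$. A maximal non-constant geodesic $x(s)$ is \emph{non-trapped} if $|x(s)|\to\infty$ at both ends of its interval of definition. We call $g$ \emph{non-trapping} if all such geodesics are non-trapped, and \emph{null non-trapping} if the null ones are. Throughout,
\[
p=\frac{2n}{n+2},\qquad p'=\frac{2n}{n-2}.
\]

Kenig, Ruiz and Sogge \cite{KRS} proved that a constant metric $G$ of \emph{arbitrary signature} satisfies
\begin{equation}\label{KRS}
\|u\|_{L^{p'}}\leq C\|(\Delta_G+b\cdot D-\alpha)u\|_{L^p},\qquad u\in C_c^\infty(\R^n),
\end{equation}
with $C$ independent of $b\in\C^n$ and $\alpha\in\C$. Guillarmou and Hassell \cite{GH} extended the elliptic case, with $b=0$, to non-trapping asymptotically conic Riemannian manifolds. To our knowledge the non-elliptic case has had no such extension.

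That case differs from the elliptic one in several ways. The characteristic set is not compact, so all large frequencies contribute for each fixed $\alpha$. The null cone has only $n-2$ non-zero principal curvatures, which makes $p'$ the endpoint restriction exponent. The spectrum is the whole real line, and there is no region of $\alpha$ in which the classical Sobolev inequality gives the answer. Finally, the Cauchy problem is of little help. Its solutions grow exponentially for $\alpha\notin(-\infty,0]$ in Lorentzian signature, and it is ill posed in the ultrahyperbolic signatures.

Our main theorem says that on a non-trapping spacetime the estimate holds without exception.

\begin{theorem}\label{main}
Let $g$ be a non-trapping asymptotically flat Lorentzian metric on $\R^n$, $n\geq 3$. There is $C>0$ such that, for every $\alpha\in\C$,
\begin{equation}\label{sob}
\|u\|_{L^{p'}}\leq C\|(\Delta_g-\alpha)u\|_{L^p},\qquad u\in\Sc(\R^n).
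\end{equation}
Consequently
\begin{equation}\label{res}
\|(\Delta_g-\alpha)^{-1}\|_{L^p\to L^{p'}}\leq C,\qquad \alpha\in\C\setminus\R,
\end{equation}
and the same bound holds for all weak limits of the resolvent on the real axis. If $g$ is only null non-trapping, these statements hold in every half-plane $\Re\alpha\leq A$, with $C$ depending on $A$.
\end{theorem}

The resolvent in \eqref{res} is defined because $\Delta_g$ is essentially self-adjoint on $C_c^\infty(\R^n)$ when $g$ is null non-trapping \cite{Va,NT}. Its boundary values at $\alpha=-m^2<0$ are the Feynman and anti-Feynman propagators \cite{GW,Ta}. On a null non-trapping spacetime these therefore map $L^p$ to $L^{p'}$ with a norm bounded independently of the mass.

For general signature we need a definition. A \emph{bound state} at $\alpha\in\R$ is a non-zero solution $u\in L^{p'}\cap H^1_{\rm loc}$ of $\Delta_gu=\alpha u$ that radiates no energy, in the sense that
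\begin{equation}\label{noflux}
\lim_{\rho\to\infty}\frac1\rho\int_{|x|<\rho}|\nabla u|^2\,dx=0 .
\end{equation}
Here and below, $\nabla$ and $|\cdot|$ are Euclidean.

\begin{theorem}\label{general}
Let $g$ be asymptotically flat, of any signature, and let $\Omega\subset\C$ be closed. Assume that
\begin{itemize}
\item[(a)] $g$ is null non-trapping and, for each sign such that $\pm\Re\alpha$ is unbounded above on $\Omega$, the geodesics with $\pm g(\dot x,\dot x)>0$ are non-trapped;
\item[(b)] no point of $\Omega\cap\R$ carries a bound state.
\end{itemize}
Then \eqref{sob} holds with one constant for all $\alpha\in\Omega$. Conversely, if $g$ is indefinite and $\alpha\neq0$ carries a bound state, then \eqref{sob} fails at $\alpha$.
\end{theorem}

At high energy no spectral hypothesis is needed, even in the presence of a large critical potential.

\begin{coro}\label{potential}
Let $g$ be non-trapping and asymptotically flat, of any signature, and let $V\in L^{n/2}(\R^n)$ be complex valued. There are $A,C>0$ such that $\|u\|_{L^{p'}}\leq C\|(\Delta_g+V-\alpha)u\|_{L^p}$ for all $|\alpha|\geq A$ and $u\in\Sc(\R^n)$.
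\end{coro}

\begin{remark}
The uniformity in $b$ in \eqref{KRS} is lost as soon as the coefficients $g^{jk}$ are not constant. Indeed, choose real $x_0,\xi_0,\omega$ with $\omega\cdot\pl_xg^{jk}(x_0)\xi_{0j}\xi_{0k}\neq0$, and choose $z$ so that $q=g^{jk}\xi_j\xi_k+i\omega\cdot\xi-z$ vanishes at $(x_0,\xi_0)$. After changing the sign of $\omega$ if necessary, $\{\Re q,\Im q\}(x_0,\xi_0)<0$. Under this bracket condition H\"ormander's construction \cite{DSZ} gives functions $u_h\neq 0$, supported in a fixed ball, with
\[
\|(h^2\Delta_g+i\omega\cdot hD-z)u_h\|_{L^2}=O(h^\infty)\|u_h\|_{L^2}.
\]
These violate the analogue of \eqref{KRS} with $b=i\omega/h$ and $\alpha=z/h^2$.
\end{remark}

\begin{remark}
Two things are not proved here. When $G$ has at least two eigenvalues of each sign, we do not know whether bound states can occur for a non-trapping metric. We also treat only flat ends, so the conic case of \cite{GH} is not contained in our results.
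\end{remark}

\subsection{Outline of the proof and previous results}

In Section \ref{sec:loc} we take a metric close to a constant one and a function whose frequencies lie in a small ball. All the relevant rays then move in nearly the same direction. Using a coordinate transverse to their wave fronts as a time variable reduces the equation to a first order evolution. This coordinate need not be timelike, and the evolution has a phase function on each half-line. The imaginary part of $\alpha$ is treated as a forcing term on intervals of suitable length.

In Section \ref{sec:glue} we sum over frequencies in a scale invariant space $X\subset L^{p'}$. This gives \eqref{sob} for every asymptotically flat metric, up to a local $H^{1/2}$ remainder. In Section \ref{sec:comm} we use the non-trapping condition to show that a sequence violating \eqref{sob} has a bound state as a weak limit. One argument covers zero, bounded and large $\alpha$. In Section \ref{sec:bound} we exclude bound states in Lorentzian signature.

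For constant coefficients, the full range of exponents in the non-elliptic case was found by Jeong, Kwon and Lee \cite{JKL}. Elliptic estimates on manifolds are proved in \cite{DKS,BSSY,GH,GHK}. For non-elliptic operators with variable coefficients there are local $L^p$ estimates \cite{KT}. There are also global Strichartz estimates for the Cauchy problem \cite{MT}, which give the Lorentzian case of \eqref{sob} at the single value $\alpha=0$ under their hypotheses. The resolvent and the Feynman problem have been studied in weighted $L^2$ spaces by Gell-Redman, Haber and Vasy \cite{GHV}, G\'erard and Wrochna \cite{GW}, Vasy \cite{Va} and Taira \cite{Ta}.

Several of our tools are adapted from earlier work. Norms combining $L^p$ with those of Agmon and H\"ormander appear in \cite{IS,MT}. The phase in Section \ref{sec:loc} is of Isozaki--Kitada type, as in \cite{BT}. Gluing by means of local smoothing comes from \cite{ST}, and the escape function is a variant of Doi's \cite{Doi}. Section \ref{sec:bound} uses the method of Froese and Herbst \cite{FH}, in a form close to that of Herbst and Skibsted \cite{HS} for elliptic operators.

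\section{Function spaces}\label{sec:spaces}

We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_q$ for the $L^q$ norm. We fix $\chi\in C_c^\infty(\{|x|<2\};[0,1])$ equal to $1$ on the unit ball. A metric is identified with its matrix $(g^{jk})$, and $Q(\xi)=G^{jk}\xi_j\xi_k$. Put
\[
P_g=D_jg^{jk}D_k,\qquad P=|g|^{1/4}\Delta_g|g|^{-1/4}=P_g+W .
\]
The function $W$ is a real symbol of order $-2-\delta$, and it suffices to prove the estimates for $P$. After a rotation, $G$ is diagonal.

Let $S_\la$, $\la\in2^{\mathbb Z}$, be a radial Littlewood--Paley decomposition, with $S_\la$ supported in $\la/2\leq|\xi|\leq2\la$. For dyadic $\kappa$ let $\Pi_\kappa=\sum_{\la>\kappa}S_\la$. Define
\[
\|v\|_M=\sup_{x_0,\rho}\rho^{-1/2}\|v\|_{L^2(B(x_0,\rho))},\qquad
\|f\|_N=\inf\sum_k\rho_k^{1/2}\|f_k\| ,
\]
where the infimum is over decompositions $f=\sum f_k$ with $f_k$ supported in a ball of radius $\rho_k$. For any orthonormal coordinates $x=(t,y)\in\R\times\R^{n-1}$ and any $s>1/2$,
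\begin{equation}\label{MN}
\|\jb{x}^{-s}v\|\lesssim\|v\|_M\lesssim\|v\|_{L^\infty_tL^2_y},\qquad
\|f\|_{L^1_tL^2_y}\lesssim\|f\|_N\lesssim\|\jb{x}^sf\| .
\end{equation}
Next set
\[
\|v\|_{X_\la}=\|v\|_{p'}+\la^{1/2}\|v\|_M,\qquad
\|f\|_{Y_\la}=\inf_{f=f_1+f_2}\big(\|f_1\|_p+\la^{-1/2}\|f_2\|_N\big),
\]
so that $|\langle f,v\rangle|\leq\|f\|_{Y_\la}\|v\|_{X_\la}$. These are translation invariant lattice norms. An operator whose kernel is dominated by an integrable function of $x-x'$ is therefore bounded in each of them. Bernstein's inequality, \eqref{MN} and duality give
\begin{equation}\label{bern}
\|\psi(D/\la)v\|_{X_\la}\lesssim\la\|v\|,\qquad \|\psi(D/\la)f\|\lesssim\la\|f\|_{Y_\la},\qquad\psi\in C_c^\infty(\R^n).
\end{equation}
Finally, let
\[
\|u\|_X^2=\sum_\la\|S_\la u\|_{X_\la}^2\quad(u\in L^{p'}),\qquad \|f\|_Y^2=\sum_\la\|S_\la f\|_{Y_\la}^2 .
\]
These norms are invariant under rigid motions, and under dyadic dilations they scale like $L^{p'}$ and $L^p$. Since $p<2<p'$, the Littlewood--Paley inequality gives
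\begin{equation}\label{LP}
\|u\|_{p'}\lesssim\|u\|_X,\qquad\|f\|_Y\lesssim\|f\|_p .
\end{equation}
From \eqref{MN} and almost orthogonality in weighted $L^2$ spaces we also get
\begin{equation}\label{smooth}
\|\jb{x}^{-s}\jb{D}^{1/2}\Pi_\kappa u\|\leq C_{s,\kappa}\|u\|_X\quad(s>1/2),
\end{equation}
so $X\subset H^{1/2}_{\rm loc}$. In the same way,
\begin{equation}\label{compY}
\|f\|_Y\leq C_\rho\|f\|_{H^{-1/2}}\quad\text{if }\operatorname{supp}f\subset B(0,\rho).
\end{equation}
In \eqref{compY} the low frequency part of $f$ is a Schwartz function and is estimated in $L^p$.

\section{Localized uniform estimates for nearly flat metrics}\label{sec:loc}

We call an asymptotically flat metric \emph{$\eps$-flat} if \eqref{af} holds with $C_\beta=\eps$ for $|\beta|\leq N_0$. Here $N_0$ is a large integer depending only on $n$. Only finitely many derivatives are used in this section and the next, and all symbol bounds there are meant up to a sufficiently high fixed order.

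\subsection{A first order evolution}

Write $x=(t,y)\in\R\times\R^d$ with $d=n-1$. Let $a_0\in C_c^\infty(\R^d)$ be real, $\eta_0\in\R^d$ and $r_0>0$. Suppose that there are a subspace $\mathcal V\subset\R^d$ of dimension $n-2$ and a constant $c>0$ with the following property. For $|\eta-\eta_0|\leq2r_0$, the restriction of $a_0''(\eta)$ to $\mathcal V$ is within $c/2$ of a fixed quadratic form whose eigenvalues have modulus at least $c$. Let $a(t,y,\eta)$ be real, with
\begin{equation}\label{abound}
|\pl_y^\beta\pl_\eta^\nu(a-a_0)|\leq C\eps\jb{t}^{-\delta-|\beta|} .
\end{equation}
Denote by $A$ the adjoint of the left quantization $a(t,y,hD_y)$.

\begin{lemma}\label{evol}
Let $\eps$ be small, let $0<h\leq1$, and let $I$ be a compact interval contained in $[0,\infty)$ or in $(-\infty,0]$. Suppose that $v\in\Sc(\R^n)$ has $y$-frequencies in $\{|h\eta-\eta_0|\leq r_0\}$ and that $(D_t-h^{-1}A)v=F_1+F_2$. Then, with all norms taken on $I\times\R^d$,
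\[
h^{1/2}\|v\|_{p'}+\|v\|_{L^\infty L^2}\lesssim\min_{t\in I}\|v(t)\|+h^{-1/2}\|F_1\|_p+\|F_2\|_{L^1L^2}.
\]
The constant is independent of $h$ and $I$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $I\subset[0,T]$.

\smallskip\noindent\textbf{The phase.} We solve $\pl_tS=a(t,y,\pl_yS)$ backwards from $S(T,y,\theta)=y\cdot\theta$. We claim that the solution exists on $[0,T]$ and that $\zeta=\pl_yS$ satisfies, uniformly in $T$,
\begin{equation}\label{zeta}
|\pl_\theta^\nu(\zeta-\theta)|\leq C\eps,\qquad|\pl_y^\beta\pl_\theta^\nu\zeta|\leq C\eps\jb{t}^{-1-\delta}\quad(\beta\neq0).
\end{equation}
By the method of characteristics, the solution persists as long as $\pl_y\zeta$ is bounded. So it suffices to prove \eqref{zeta} on an interval $[t_1,T]$ on which it is known with $\eps^{2/3}$ in place of $C\eps$.

Apply $\pl_y^\beta\pl_\theta^\nu$ to the equation $(\pl_t-a_\eta\cdot\pl_y)\zeta=a_y$, and move everything except the transport term to the right. If $\beta\neq0$, each term on the right has two explicit $y$-derivatives on $a$, or has two factors that each carry a $y$-derivative. It is therefore $O(\eps\jb{t}^{-2-\delta})$. Integration from $T$ along characteristics gives the second bound. If $\beta=0$, each term has a factor carrying a $y$-derivative, so it is $O(\eps\jb{t}^{-1-\delta})$ by what was just shown. This gives the first bound.

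\smallskip\noindent\textbf{The parametrix.} Let $\varphi(\theta)=\chi((\theta-\eta_0)/r_0)$, with $\chi$ now a cutoff on $\R^d$. For an amplitude $q(t,y,\theta)$ put
\[
J_q(t)w(y)=(2\pi h)^{-d/2}\int e^{iS(t,y,\theta)/h}q(t,y,\theta)\varphi(\theta)w(\theta)\,d\theta,\qquad J=J_1.
\]
If $\bar\zeta$ is the mean of $\zeta$ on the segment from $y$ to $y'$, then
\[
e^{-iS/h}A^*e^{iS/h}=(2\pi h)^{-d}\iint e^{i(y-y')\cdot\eta/h}a(t,y,\eta+\bar\zeta)\,dy'd\eta=a(t,y,\zeta)-hq .
\]
The remainder $q$ defined by this formula is controlled by the derivatives of $\pl_{y'}\pl_\eta[a(t,y,\eta+\bar\zeta)]$. By \eqref{zeta}, $q$ and its derivatives are $O(\eps\jb{t}^{-1-\delta})$. Thus $(D_t-h^{-1}A^*)J=J_q$, and $w(t)=J(t)^*v(t)$ solves
\begin{equation}\label{weq}
D_tw=J^*F_1+J^*F_2-J_q^*v .
\end{equation}

\smallskip\noindent\textbf{Kernel bounds.} The kernel of $J(t)J(t')^*$ is $(2\pi h)^{-d}\int e^{i\Psi/h}\varphi^2\,d\theta$, where $\Psi=S(t,y,\theta)-S(t',y',\theta)$. The eikonal equation and \eqref{zeta} give
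\begin{equation}\label{Psi}
\Psi=(y-y')\cdot\theta+(t-t')a_0(\theta)+O\big(\eps(|y-y'|+|t-t'|)\big),
\end{equation}
and the error obeys the same bound after differentiation in $\theta$. If $|y-y'|$ exceeds a large multiple of $|t-t'|$, integration by parts bounds the kernel by $Ch^{-d}\jb{(y-y')/h}^{-n}$. Otherwise we apply stationary phase along $\mathcal V$. In both cases the kernel is $O(h^{-d}\jb{(t-t')/h}^{-(n-2)/2})$.

At $t=t'$ the first bound and Schur's test give $\|J(t)\|_{2\to2}\lesssim1$. The same argument gives $\|J_q(t)\|_{2\to2}\lesssim\eps\jb{t}^{-1-\delta}$. Still at $t=t'$, deform $\Psi$ linearly to $(y-y')\cdot\theta$. Differentiating in the deformation parameter brings down a factor $O(\eps|y-y'|/h)$, so integration by parts and Schur's test show that
\begin{equation}\label{approxid}
J(t)J(t)^*-\varphi^2(hD_y)=O(\eps)\quad\text{on }L^2(\R^d)\text{ and on }L^{p'}(\R^d).
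\end{equation}

Interpolating between the $L^2$ bound and the kernel bound, we get
\[
\|J(t)J(t')^*\|_{p\to p'}\lesssim h^{-1}|t-t'|^{-1+2/n}.
\]
Since $1/p-1/p'=2/n$, the Hardy--Littlewood--Sobolev inequality and the $TT^*$ argument give, for any $t_0\in I$ and $w_0\in L^2$,
\[
\|J(\cdot)w_0\|_{p'}\lesssim h^{-1/2}\|w_0\|,
\]
\[
h^{1/2}\Big\|J(t)\int_{t_0}^tJ^*F_1\Big\|_{p'}+\sup_t\Big\|\int_{t_0}^tJ^*F_1\Big\|\lesssim h^{-1/2}\|F_1\|_p .
\]
Integrate \eqref{weq} from $t_0$, and apply Minkowski's inequality to its last two terms. The result is
\[
h^{1/2}\|Jw\|_{p'}+\|Jw\|_{L^\infty L^2}\lesssim\|v(t_0)\|+h^{-1/2}\|F_1\|_p+\|F_2\|_{L^1L^2}+\eps\|v\|_{L^\infty L^2}.
\]
As $v=\varphi^2(hD_y)v$, \eqref{approxid} lets us replace $Jw$ by $v$ and absorb the terms containing $\eps$.
\end{proof}

\subsection{The estimate at one frequency}

\begin{prop}\label{onefreq}
Given $G$ and $\delta$, there are $\eps,C>0$ with the following property. If $g$ is $\eps$-flat, $\la\geq1$, $\alpha\in\C$, and $v\in\Sc$ has frequencies in $\{\la/2\leq|\xi|\leq2\la\}$, then
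\[
\|v\|_{X_\la}\leq C\|(P_g-\alpha)v\|_{Y_\la}.
\]
\end{prop}

\begin{proof}
Let $h=1/\la$, $\gamma=\Im\alpha$ and $f=(P_g-\alpha)v$. Every semiclassical symbol used below is a function of $\xi$ plus a term that is $O(\eps\jb{x}^{-\delta})$ as a symbol in $x$. The remainders in the leading order formulas for products and adjoints contain an $x$-derivative, so they are $O(\eps h\jb{x}^{-1-\delta})$. By \eqref{MN} with $s=(1+\delta)/2$,
\begin{equation}\label{rem}
\text{these remainders map $M$ to $N$ with norm $O(\eps h)$.}
\end{equation}
In particular $\|[P_g,\psi(hD)]v\|_{Y_\la}\lesssim\eps\|v\|_{X_\la}$ for $\psi\in C_c^\infty$. Using a finite partition of unity, we may thus assume that the frequencies of $v$ lie in $\{|h\xi-\xi_0|\leq r_0\}$, where $1/2\leq|\xi_0|\leq2$. The radius $r_0$ is chosen small in terms of $G$, and then $\eps$ is chosen small. Let $\psi(\xi)=\chi((\xi-\xi_0)/r_0)$.

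\smallskip\noindent\textbf{The elliptic case.} Suppose that $|Q(\xi_0)-h^2\alpha|\geq C_1r_0$, with $C_1=C_1(G)$ large. Plancherel's theorem gives $\|v\|\lesssim h^2\|\psi(hD)f\|+\eps\|v\|$. The estimate follows from \eqref{bern}.

\smallskip\noindent\textbf{The characteristic case.} Otherwise $E=h^2\Re\alpha$ is within $C_1r_0$ of $Q(\xi_0)$. Order the coordinates as $x=(t,y)$, $\xi=(\tau,\eta)$, so that $|\tau_0|\geq|\xi_0|/\sqrt n$. Write $Q=G_1\tau^2+G'\eta\cdot\eta$. On a neighbourhood of $\xi_0$ whose size depends only on $G$, the equations $Q(\xi)=E$ and $g^{jk}\xi_j\xi_k=E$ have simple roots $\tau=a_0(\eta)$ and $\tau=a(x,\eta)$. Differentiating the first equation twice gives
\[
a_0''=-\frac{G'}{G_1a_0}-\frac{a_0'\otimes a_0'}{a_0}.
\]
This is a rank one perturbation of a uniformly invertible matrix. Hence $a_0''(\eta_0)$ has $n-2$ eigenvalues of modulus at least $c(G)$, and we take for $\mathcal V$ the span of their eigenvectors. Multiply $a_0$ and $a$ by a cutoff in $\eta$ equal to $1$ for $|\eta-\eta_0|\leq2r_0$. The hypotheses of Lemma \ref{evol} then hold, uniformly in $E$ and $\xi_0$.

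On the support of $\psi$ we have $g^{jk}\xi_j\xi_k-E=e\cdot(\tau-a)$, with $e$ bounded away from zero. The operator $B=(\psi/e)(x,hD)$ is uniformly bounded on $L^p$, $L^2$ and $N$. By \eqref{rem},
\[
(D_t-h^{-1}A)v=hBf+ih\gamma Bv+Rv,\qquad\|Rv\|_N\lesssim\eps\|v\|_M .
\]
Write $f=f_1+f_2$, and apply Lemma \ref{evol} on each interval $I=[kL,(k+1)L]$, $k\in\mathbb Z$, with $F_1=hBf_1$. We have
\[
\min_I\|v(t)\|\leq L^{-1/2}\|v\|_{L^2(I\times\R^d)},\qquad
\|Bv\|_{L^1(I;L^2)}\leq L^{1/2}\|Bv\|_{L^2(I\times\R^d)}.
\]
Taking the $\ell^{p'}$ norm in $k$ and using \eqref{MN}, we obtain
\[
\|v\|_{X_\la}\lesssim\big((hL)^{-1/2}+(hL)^{1/2}|\gamma|\big)\|v\|+\|f\|_{Y_\la}+\eps\|v\|_{X_\la}.
\]
Choose $hL=1/|\gamma|$, or let $L\to\infty$ if $\gamma=0$. Since $|\gamma|\|v\|^2=|\Im\langle f,v\rangle|\leq\|f\|_{Y_\la}\|v\|_{X_\la}$, the proposition follows.
\end{proof}

\section{Estimates with a local remainder}\label{sec:glue}

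We first sum over frequencies, still for a nearly flat metric.

\begin{prop}\label{small}
If $g$ is $\eps$-flat with $\eps=\eps(G,\delta)$ small, then $\|u\|_X\leq C\|(P_g-\alpha)u\|_Y$ for all $\alpha\in\C$ and $u\in\Sc$.
\end{prop}

\begin{proof}
Let $f=(P_g-\alpha)u$ and $\tilde S_\la=\sum_{\la/4\leq\mu\leq4\la}S_\mu$. We show that
\begin{equation}\label{dyadic}
\|S_\la u\|_{X_\la}\lesssim\|S_\la f\|_{Y_\la}+\eps\|\tilde S_\la u\|_{X_\la}+\eps\min(\la^{-1},\la^\delta)\|u\|_{p'} .
\end{equation}
Taking $\ell^2$ norms in $\la$ and using \eqref{LP} then proves the proposition.

\smallskip\noindent\textbf{High frequencies.} For $\la\geq1$ we have
\[
(P_g-\alpha)S_\la u=S_\la f+[P_g,S_\la]\tilde S_\la u-S_\la(P_g-P_G)(1-\tilde S_\la)u .
\]
By \eqref{rem}, the second term is $O(\eps\|\tilde S_\la u\|_{X_\la})$ in $Y_\la$. The two multipliers in the third term have disjoint supports, so its symbol expansion vanishes to all orders. Each order gains a factor $\la^{-1}\jb{x}^{-1}$. Its kernel is thus $O(\eps\la^{-1}\jb{x}^{-n}\jb{x'}^{-n})$, and its norm from $L^{p'}$ to $L^p$ is $O(\eps/\la)$. Proposition \ref{onefreq} gives \eqref{dyadic}.

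\smallskip\noindent\textbf{Low frequencies.} For $\la<1$ put $k_\la=\chi(\la x)(g-G)$ and $g_\la=g-k_\la$. The metric $g_\la(x/\la)$ is $C\eps\la^\delta$-flat. Rescale and apply to it the case $\la=1$. This gives \eqref{dyadic} with the additional term $\|S_\la D_jk_\la^{jl}D_lu\|_p$ on the right. By duality and H\"older's inequality, that term is bounded by a constant times
\[
\big(\la^2\|k_\la\|_{n/2}+\la\|\nabla k_\la\|_{n/2}\big)\|u\|_{p'}\lesssim\eps\la^\delta\|u\|_{p'} .
\]
The last step uses $\delta<1$.
\end{proof}

\begin{coro}\label{glue}
For every asymptotically flat metric there are $\rho,C>0$ such that
\[
\|u\|_X\leq C\|(P-\alpha)u\|_p+C\|\chi(x/\rho)u\|_{H^{1/2}},\qquad\alpha\in\C,\ u\in\Sc.
\]
\end{coro}

\begin{proof}
The metric $G+(1-\chi(x/R))(g-G)$ equals $g$ for $|x|\geq2R$. It is $CR^{-\delta/2}$-flat, with $\delta/2$ in place of $\delta$. So, for large $R$, the conclusion of Proposition \ref{small} holds for functions supported in $|x|\geq2R$.

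For any $x_0$ and small dyadic $r$, the metric $g(x_0)+\chi(x)(g(x_0+rx)-g(x_0))$ is $Cr$-flat, with limit $g(x_0)$. By translation and scaling, the same conclusion holds for functions supported in a small ball about $x_0$.

Take a finite partition of unity $\{\chi_i\}$ subordinate to these sets, and apply the estimates to $\chi_iu$. By \eqref{LP} and \eqref{compY},
\[
\|u\|_X\lesssim\|(P-\alpha)u\|_p+\|Wu\|_p+\sum_i\|[P_g,\chi_i]u\|_{H^{-1/2}} .
\]
The commutators are first order operators with compactly supported coefficients. Moreover $\|Wu\|_p\leq C\rho^{-\delta}\|u\|_{p'}+C\|\chi(x/\rho)u\|$. It remains to take $\rho$ large.
\end{proof}

\section{The positive commutator estimate}\label{sec:comm}

In this section we assume hypothesis (a) of Theorem \ref{general}. Let $\ell(x,\xi)=g^{jk}\xi_j\xi_k$, let $H$ be its Hamilton vector field, and let $r=|x|$. The class $S^{k,l}$ consists of the symbols with $|\pl_x^\beta\pl_\xi^\nu a|\lesssim\jb{\xi}^{k-|\nu|}\jb{x}^{l-|\beta|}$, and $\Op$ is the left quantization. We use the standard calculus for these classes \cite[\S\S18.5--18.6]{Ho}, including the sharp G{\aa}rding inequality:
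\begin{equation}\label{garding}
\Re\langle\Op(a)v,v\rangle\geq-C\|\jb{x}^{(l-1)/2}\jb{D}^{(k-1)/2}v\|^2\quad\text{if }0\leq a\in S^{k,l}.
\end{equation}

\subsection{Convex weights and an escape function}

Let $\vartheta$ be smooth and non-decreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $k>0$ and $L\geq1$ define
\begin{equation}\label{Theta}
\Theta(r)=\vartheta(r/R)\exp(-r^{-\delta/2})\Big(\frac{r}{1+r/L}\Big)^k,\qquad\Phi(x)=\int_0^{|x|}\Theta,
\end{equation}
and put $\Theta_*=\min(\Theta',\Theta/r)$. Then $\Theta$ is a symbol of order $k$ uniformly in $L$, and of order $0$ for fixed $L$. Logarithmic differentiation gives
\begin{equation}\label{Thetalow}
\Theta_*\geq\tfrac\delta2r^{-1-\delta/2}\Theta,\qquad\Theta_*\geq c_kr^{k-1}(1+r/L)^{-k-1}\quad\text{for }r\geq2R .
\end{equation}
The Christoffel symbols are $O(r^{-1-\delta})$. For large $R$, independent of $k$ and $L$, the covariant Hessian therefore satisfies
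\begin{equation}\label{convex}
\Hess_g\Phi(Z,\bar Z)\geq(\Theta_*-Cr^{-1-\delta}\Theta)|Z|^2\geq\tfrac12\Theta_*|Z|^2,\qquad Z\in\C^n.
\end{equation}
Neither the signature nor hypothesis (a) plays any role in this inequality.

Now set
\[
m_L(\xi)=\frac{|\xi|}{1+|\xi|/L},\qquad b_L=\chi(x/L)\jb{x}^{-1/2}(|\xi|m_L)^{1/2}.
\]

\begin{lemma}\label{escape}
There are real symbols $a_L,e_{L,+},e_{L,-}$ on $\{\xi\neq0\}$ and $c>0$ such that
\begin{equation}\label{pos}
Ha_L+\ell\,(e_{L,+}^2-e_{L,-}^2)\geq c\,b_L^2\qquad\text{for all }L\geq1,
\end{equation}
with $e_{L,\pm}=0$ if $\pm\Re\alpha$ is unbounded above on $\Omega$. Away from $\xi=0$, the families $a_L$ and $e_{L,\pm}$ are bounded in $S^{1,\delta/2}$ and $S^{0,-1}$ respectively. For fixed $L$ they belong to $S^{0,0}$ and $S^{-1/2,-1}$.
\end{lemma}

\begin{proof}
Take $k=\delta/2$ in \eqref{Theta} and put $a_\infty=H\Phi/|\xi|$. We have $H^2\Phi=\Hess_g\Phi(Hx,Hx)$ and $|Hx|\gtrsim|\xi|$. Both $H\log|\xi|$ and $H\log m_L$ are $O(\jb{x}^{-1-\delta}|\xi|)$, uniformly in $L$. For large $R$, \eqref{Thetalow} and \eqref{convex} thus give
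\begin{equation}\label{ext}
H(m_La_\infty)\geq c\,m_L|\xi|\Theta_* .
\end{equation}

Let $\phi$ be smooth, positive on $(0,\infty)$ and zero elsewhere. For each sign such that $\pm\Re\alpha$ is bounded above on $\Omega$, put
\[
e_{L,\pm}=\chi(x/2R)(m_L/|\xi|)^{1/2}\phi(\pm\ell/|\xi|^2).
\]
For the other signs put $e_{L,\pm}=0$. The second term in \eqref{pos} is then non-negative. Let $K$ be the compact subset of $\{r\leq2R,\ |\xi|=1\}$ on which it vanishes. By (a), every point of $K$ lies on a non-trapped geodesic.

Regard $H/|\xi|$ as a vector field on the cosphere bundle, and fix $K_0$ with $|Hm_L|\leq K_0|\xi|m_L$. The trajectory of a point $z\in K$ reaches $\{r>2R\}$. Choose a flow box around this arc, with coordinates $(s,w)$ in which $H/|\xi|=\pl_s$ and $z=(0,0)$. Define a function of degree $0$ in $\xi$ by
\[
a_z=e^{(K_0+1)s}\phi_1(s)\phi_2(s)\phi_3(w)\geq0 .
\]
Here $\phi_1$ is non-decreasing, vanishes near the entrance of the box, and is positive at $0$. The factor $\phi_2$ cuts off at the exit, inside $\{r>2R\}$, and $\phi_3$ is a bump function with $\phi_3(0)=1$. Then $H(m_La_z)\geq m_L|\xi|a_z$, except over a compact subset of $\{r>2R\}$, where it is $O(m_L|\xi|)$.

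Choose finitely many points $z$ such that $\sum a_z>0$ on $K$, and put $a_L=m_L(C_0a_\infty+\sum a_z)$. For large $C_0$, \eqref{ext} and \eqref{Thetalow} give \eqref{pos} in $\{r\geq2R\}$. In $\{r\leq2R\}$ it follows by compactness.
\end{proof}

\subsection{Sequences that violate the estimate}

\begin{prop}\label{limit}
Let $\alpha_j\in\Omega$ and $u_j\in\Sc$ satisfy $\|u_j\|_X=1$ and $\|(P-\alpha_j)u_j\|_p\to0$. Suppose that $u_j\rightharpoonup u$ in $L^{p'}$. Then $u\neq0$, $u\in H^1_{\rm loc}$, and $u$ satisfies \eqref{noflux}.
\end{prop}

\begin{proof}
Write $\alpha_j=\beta_j+i\gamma_j$ and $f_j=(P-\alpha_j)u_j$. Then
\begin{equation}\label{gamma}
|\gamma_j|\|u_j\|^2\leq\|f_j\|_p\|u_j\|_{p'}\lesssim\|f_j\|_p .
\end{equation}
Fix $\kappa$ and put $v_j=\Pi_\kappa u_j$, so that
\begin{equation}\label{veq}
(P-\beta_j)v_j=\Pi_\kappa f_j+i\gamma_jv_j+[P,\Pi_\kappa]u_j .
\end{equation}
With $s=1/2+\delta/4$, let
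\[
\mathcal R_j=\|\jb{x}^{-s}\Pi_{\kappa/8}u_j\|^2+\|\jb{x}^{-2}u_j\|^2 .
\]
This quantity dominates $\|\jb{x}^{-s}v_j\|^2$, and it is bounded by \eqref{LP} and \eqref{smooth}. Those bounds hold with slightly weaker weights, and $X\subset H^{1/2}_{\rm loc}$. By Rellich's theorem, therefore,
\begin{equation}\label{Rj}
\mathcal R_j\to0\quad\text{if }u=0.
\end{equation}

Cut off the symbols in Lemma \ref{escape} near $\xi=0$, leaving them unchanged for $|\xi|\geq\kappa/2$. Put
\[
A=\Op(a_L),\qquad E=\Op(e_{L,+})^*\Op(e_{L,+})-\Op(e_{L,-})^*\Op(e_{L,-}),
\]
\[
I_j=\Re\big\langle(i[P,A]+EP)v_j,v_j\big\rangle .
\]
To bound $I_j$ from above, write $P=(P-\beta_j)+\beta_j$. This expresses $I_j$ through $\beta_j\langle Ev_j,v_j\rangle$ and the pairings of \eqref{veq} with $Av_j$, $A^*v_j$ and $Ev_j$.

By the choice of $e_{L,\pm}$, we have $\beta_j\langle Ev_j,v_j\rangle\leq C\mathcal R_j$. For fixed $L$, the operators $A$, $A^*$ and $E$ are bounded on $L^2$ and on $L^{p'}$. By \eqref{gamma}, the first two terms of \eqref{veq} thus contribute at most $C_L\|f_j\|_p$. The operator $[P,\Pi_\kappa]$ has symbol in $S^{-\infty,-1-\delta}$, and it differs from $[P,\Pi_\kappa]\Pi_{\kappa/8}$ by an operator with Schwartz kernel. Since $a_L$ is bounded in $S^{1,\delta/2}$ and $2s=1+\delta/2$, the last term of \eqref{veq} contributes at most $C\mathcal R_j$. Hence
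\[
I_j\leq C_L\|f_j\|_p+C\mathcal R_j,
\]
with $C$ independent of $L$.

For the lower bound, note that the principal symbol of $i[P,A]+EP-c\Op(b_L)^*\Op(b_L)$ is non-negative for $|\xi|\geq\kappa/2$, by \eqref{pos}. Its values for smaller $\xi$ do not affect the action of its left quantization on $v_j$. The symbol is bounded in $S^{2,\delta/2-1}$ uniformly in $L$, and it lies in $S^{1,-1}$ for fixed $L$. Apply \eqref{garding} in each of these two classes. In the first, the error is $C\|\jb{x}^{\delta/4-1}\jb{D}^{1/2}v_j\|^2$, which is bounded by \eqref{smooth}. In the second it is $C_L\|\jb{x}^{-1}v_j\|^2$. We obtain
\begin{align}
\|\Op(b_L)v_j\|^2&\leq C_L\|f_j\|_p+C,\label{first}\\
\|\Op(b_L)v_j\|^2&\leq C_L(\|f_j\|_p+\mathcal R_j).\label{second}
\end{align}

Suppose that $u=0$. The symbol $b_L$ is elliptic of order $1/2$ over $\{r<L\}$. So \eqref{Rj} and \eqref{second} imply that $u_j\to0$ in $H^{1/2}_{\rm loc}$. Corollary \ref{glue} then gives $\|u_j\|_X\to0$, a contradiction. Thus $u\neq0$.

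In \eqref{first}, let $j\to\infty$ and then $L\to\infty$. This shows that $\jb{x}^{-1/2}|D|\Pi_\kappa u\in L^2$, and hence that $\jb{x}^{-1/2}\nabla\Pi_\kappa u\in L^2$. It follows that $u\in H^1_{\rm loc}$ and that $\Pi_\kappa u$ satisfies \eqref{noflux}. Finally $\|u\|_X\leq1$ by lower semicontinuity, so
\[
\|\nabla(1-\Pi_\kappa)u\|_M\lesssim\sum_{\la\leq\kappa}\la\|S_\la u\|_M\lesssim\kappa^{1/2}.
\]
As $\kappa$ is arbitrary, $u$ satisfies \eqref{noflux}.
\end{proof}

\begin{proof}[Proof of the estimate in Theorem \ref{general}]
We prove the stronger bound $\|u\|_X\leq C\|(P-\alpha)u\|_p$ for $\alpha\in\Omega$. If it fails, there is a sequence as in Proposition \ref{limit}, and we may assume that $\alpha_j\to\alpha\in\Omega\cup\{\infty\}$.

If $\alpha=\infty$, then $u_j=(Pu_j-f_j)/\alpha_j\to0$ as distributions. If $\alpha\in\C\setminus\R$, then $\|u_j\|\to0$ by \eqref{gamma}. Both contradict $u\neq0$. So $\alpha$ is real and $Pu=\alpha u$. Since $\jb{x}^{-1-\delta}u\in L^2$, the function $|g|^{-1/4}u$ also satisfies \eqref{noflux}. It is a bound state, contrary to (b).
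\end{proof}

\begin{proof}[Proof of Corollary \ref{potential}]
If the corollary fails, there are $u_j\in\Sc$ and $|\alpha_j|\to\infty$ with $\|u_j\|_X=1$ and $\|(P+V-\alpha_j)u_j\|_p\to0$. As above $u_j\rightharpoonup0$, so $u_j\to0$ in $L^2_{\rm loc}$. Approximating $V$ in $L^{n/2}$ by bounded compactly supported functions, we see that $\|Vu_j\|_p\to0$. Proposition \ref{limit}, with $\Omega=\C$, gives a contradiction.
\end{proof}

\section{Estimates for bound states}\label{sec:bound}

In this section integrals are taken with the volume form of $g$, and $\nabla^g$ is the metric gradient. Suppose that $u\in H^1_{\rm loc}$ and $\Delta_gu\in L^2_{\rm loc}$. By Friedrichs' lemma, its mollifications $u_\eps$ converge in $H^1_{\rm loc}$, and $\Delta_gu_\eps\to\Delta_gu$ in $L^2_{\rm loc}$. This justifies the integrations by parts below.

\subsection{Decay when $\alpha\neq0$}

\begin{lemma}\label{poly}
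If $u$ is a bound state at $\alpha\neq0$, then $\jb{x}^k(|u|+|\nabla u|)\in L^2$ for all $k$.
\end{lemma}

\begin{proof}
For real $w\in C_c^\infty$ we have the virial and energy identities
\begin{align}
4\int\Hess_gw(\nabla^gu,\nabla^g\bar u)&=\int(\Delta_g^2w)|u|^2,\label{vir}\\
\alpha\int w|u|^2&=\int w\,g(\nabla^gu,\nabla^g\bar u)+\frac12\int(\Delta_gw)|u|^2.\label{en}
\end{align}
Take $w=\chi(x/\rho)\Phi$ in \eqref{vir}, with $\Phi$ as in \eqref{Theta}. For fixed $L$, the terms in which the cutoff is differentiated tend to $0$ as $\rho\to\infty$. This follows from \eqref{noflux} and $u\in L^{p'}$. Now use \eqref{convex} and \eqref{Thetalow}, and let $L\to\infty$. We get
\[
\int_{r\geq2R}r^{k-1}|\nabla u|^2\leq C_k\int\jb{x}^{k-3}|u|^2,\qquad k>0 .
\]
If the right side is finite, then \eqref{en} with $w=\chi(x/\rho)\jb{x}^{k-1}$ shows that $\int\jb{x}^{k-1}|u|^2<\infty$. The right side is finite for $k=1/2$, by H\"older's inequality. Induction in steps of $2$ finishes the proof.
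\end{proof}

\begin{lemma}\label{rate}
Let $u$ be a bound state at $\alpha\neq0$, and let
\[
\sigma_0=\sup\{\sigma\geq0:\ e^{\sigma r}(|u|+|\nabla u|)\in L^2\}.
\]
If $\sigma_0<\infty$, then $\sigma_0>0$ and $-\alpha/\sigma_0^2$ is an eigenvalue of $G$.
\end{lemma}

\begin{proof}
Suppose that $\sigma_0$ is finite and the conclusion fails. Then the two non-negative functions
\[
q_1(\omega)=\sigma_0^2\big(|G\omega|^2-Q(\omega)^2\big),\qquad q_2(\omega)=\big(\alpha+\sigma_0^2Q(\omega)\big)^2
\]
have no common zero on the unit sphere. We evaluate them at $\omega=x/r$. Let $\sigma=\max(\sigma_0-\eps,0)$. For $k\geq1$ and $r\geq R$ put
\[
F=\sigma r+4\log r+k\log(1+2\eps r/k),\qquad\tau=F'=\sigma+\frac4r+\frac{2\eps}{1+2\eps r/k}.
\]
We write $o(1)$ for quantities that tend to $0$ as $\eps\to0$ and $R\to\infty$, uniformly in $k$ and in $r\geq R$. Then
\[
\tau=\sigma_0+o(1),\qquad r\tau'=o(1),\qquad r\tau\geq4,\qquad|\tau^{(l)}|\leq l!\,\tau r^{-l}.
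\]

We have $e^F(\Delta_g-\alpha)e^{-F}=A+B$, where
\[
A=\Delta_g-\mu,\qquad\mu=\alpha+g(\nabla^gF,\nabla^gF),\qquad B=2\nabla^gF-(\Delta_gF).
\]
The operator $A$ is symmetric and $B$ is antisymmetric. For $v\in C_c^\infty(\{r>R\})$, the usual commutator computation, valid in any signature, gives
\begin{multline*}
\|(A+B)v\|^2=\|Av\|^2+\|Bv\|^2+4\int\Hess_gF(\nabla^gv,\nabla^g\bar v)\\
+\int\big(4\Hess_gF(\nabla^gF,\nabla^gF)-\Delta_g^2F\big)|v|^2 .
\end{multline*}
Here
\[
\Hess_gF(Z,\bar Z)=\tau'|\omega\cdot Z|^2+\frac\tau r\big((1+o(1))|Z|^2-|\omega\cdot Z|^2\big)\geq\frac\tau r\big(\tfrac12|Z|^2-2|\omega\cdot Z|^2\big).
\]
Also $|Bv|^2\geq2\tau^2|\omega\cdot\nabla^gv|^2-C\tau^2r^{-2}|v|^2$. Since $r\tau\geq4$, this absorbs the negative radial term of the Hessian. Using $\nabla^gF=\tau(G\omega+o(1))$ in the last integral, we find
\[
\|(A+B)v\|^2\geq\|Av\|^2+\int\frac\tau r\Big(c|\nabla v|^2+(4q_1-o(1))|v|^2\Big).
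\]
Next, pair the identity $\mu v=\Delta_gv-Av$ with $(\tau\mu/r)v$ and integrate by parts. This gives
\[
\int\frac\tau r(q_2-o(1))|v|^2\leq\|Av\|^2+C\int\frac\tau r|\nabla v|^2 .
\]
Since $q_1+q_2$ has a positive lower bound, we can fix $\eps$ and $R$ so that
\begin{equation}\label{carleman}
\int\frac\tau r\big(|\nabla v|^2+|v|^2\big)\leq C\|e^F(\Delta_g-\alpha)e^{-F}v\|^2,
\end{equation}
with $C$ independent of $k$.

Take $v=e^F(1-\chi(x/2R))u$. It lies in $H^1$, by Lemma \ref{poly} if $\sigma_0=0$ and because $\sigma<\sigma_0$ otherwise. Cutting off and mollifying shows that \eqref{carleman} applies to $v$. The right side is an integral over a fixed annulus, so it stays bounded as $k\to\infty$. Fatou's lemma gives $e^{(\sigma+2\eps)r}(|u|+|\nabla u|)\in L^2$. This is a contradiction, as $\sigma+2\eps>\sigma_0$.
\end{proof}

The eigenvalues of $G$ depend on the choice of linear coordinates, whereas \eqref{af} and the notion of a bound state do not. This removes the exceptional rates.

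\begin{prop}\label{superexp}
If $g$ is indefinite and $u$ is a bound state at $\alpha\neq0$, then $e^{\sigma|x|}(|u|+|\nabla u|)\in L^2$ for every $\sigma$.
\end{prop}

\begin{proof}
Let $\eta_1$ be a covector with $\alpha Q(\eta_1)>0$. Complete it to a $Q$-orthogonal basis $\eta_1,\dots,\eta_n$, scaled so that $|Q(\eta_j)|\leq\eps$ for $j\geq2$. In the coordinates $\eta_j\cdot x$, the matrix $G$ is $\operatorname{diag}(Q(\eta_j))$. Its eigenvalues of sign opposite to $\alpha$ have modulus at most $\eps$. Lemma \ref{rate}, applied in these coordinates, gives $\sigma_0^2\geq|\alpha|/\eps$.

The radial variable in these coordinates is at least $|\eta_1\cdot x|$, and $\eps$ is arbitrary. Hence $e^{\sigma|\eta_1\cdot x|}(|u|+|\nabla u|)\in L^2$ for all $\sigma$. The admissible covectors $\eta_1$ form a non-empty open set, which contains a basis. The proposition follows.
\end{proof}

Cutting off and mollifying such a bound state gives functions $u_j\in C_c^\infty$ with $u_j\to u$ in $L^{p'}$ and $(\Delta_g-\alpha)u_j\to0$ in $L^p$. This proves the last assertion of Theorem \ref{general}.

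\subsection{The Lorentzian case}

Let $g$ now be Lorentzian, and write $x=(t,y)$ with $t$ the time coordinate of $G$. We use three standard facts.
\begin{itemize}
\item A closed acausal hypersurface that is met by every inextendible null geodesic is a Cauchy hypersurface. This is Geroch's criterion \cite[Ch.~14]{ON}.
\item On a globally hyperbolic spacetime, an inextendible causal curve eventually leaves every compact set in both directions \cite[Ch.~14]{ON}.
\item On such a spacetime, a distributional solution of $\Delta_gu=\alpha u$ that is supported in the future of a Cauchy hypersurface vanishes \cite[Theorem 3.1.1]{BGP}.
\end{itemize}

\begin{prop}\label{lorentz}
If $g$ is Lorentzian, asymptotically flat and null non-trapping, then its timelike geodesics are non-trapped and it has no bound states.
\end{prop}

\begin{proof}
Since $\R^n$ is simply connected, $g$ is time orientable. The complement of a large ball is connected, so we may assume that $\pl_t$ is future directed there. In that region every future directed causal curve satisfies $\dot t\geq c|\dot x|$.

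For large $T$, the hyperplane $\Sigma=\{t=-T\}$ can thus be crossed by such curves only upwards, so it is acausal. Along a future directed null geodesic $|x|\to\infty$ at both ends. This forces $t\to-\infty$ at the past end and $t\to+\infty$ at the future end, so the geodesic meets $\Sigma$. Hence $\Sigma$ is a Cauchy hypersurface, $g$ is globally hyperbolic, and timelike geodesics are non-trapped.

Let $u$ be a bound state at $\alpha$. Fix $\rho_0>0$, and for $t\leq-T$ put
\[
\mathcal E(t)=\int_{|y|\leq\rho_0+2|t|}\big(|\nabla u|^2+|\alpha||u|^2\big)\,dy .
\]
For large $T$ the lateral boundary of this region is spacelike, and energy only flows out through it as $t$ increases. The first derivatives of $g$ are $O(|t|^{-1-\delta})$, which is integrable. The energy inequality for the multiplier $\pl_t$ therefore gives
\[
\mathcal E(t_1)\leq Ce^{C|\alpha|^{1/2}|t|}\,\mathcal E(t)\qquad\text{for almost all }t\leq t_1\leq-T .
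\]
Average over $t\in[-2\rho,-\rho]$ and let $\rho\to\infty$. The right side tends to $0$, by \eqref{noflux} if $\alpha=0$ and by Proposition \ref{superexp} if $\alpha\neq0$. Since $\rho_0$ is arbitrary, $\nabla u=0$ on $\{t<-T\}$. As $u\in L^{p'}$, it vanishes there. By the third fact above $u=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $g$ is non-trapping, Proposition \ref{lorentz} shows that the hypotheses of Theorem \ref{general} hold with $\Omega=\C$. If $g$ is only null non-trapping, they hold with $\Omega=\{\Re\alpha\leq A\}$, because (a) then concerns only null and timelike geodesics. This proves \eqref{sob}.

For a null non-trapping asymptotically flat Lorentzian metric and $\alpha\notin\R$, the resolvent $(\Delta_g-\alpha)^{-1}$ maps $\Sc$ into $\Sc$, by a theorem of Taira \cite{Ta}. Applying \eqref{sob} to $(\Delta_g-\alpha)^{-1}f$ with $f\in\Sc$ gives \eqref{res} by density. The bound passes to weak limits by lower semicontinuity of the norm.
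\end{proof}

\end{document}
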